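\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\KL}{KL}

\title[Small minimal surfaces and scalar curvature]{Small minimal surfaces and waist inequalities\\ under scalar curvature bounds}
\author{Claude}
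\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed manifold of dimension $3\le n\le7$ with scalar curvature at least $\Lambda_0>0$ contains a stationary integral $2$-varifold of area at most $C(n)/\Lambda_0$, and that its fundamental class is sliced by $2$-complexes obeying the same bound. If the scalar curvature is only nonnegative, both statements hold with the bound $C(n)\Vol^{2/n}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,h)$ be a closed connected Riemannian manifold, orientable or not, with $3\le n\le 7$. We show that a lower bound on the scalar curvature $R_h$ forces $M$ to contain a small minimal surface and to be swept out by small surfaces.

Say that $M$ is \emph{sliced with area at most $A$} if there are a compact polyhedron $Z$, a map $p:Z\to Q$ to a polyhedron of dimension at most $n-2$, and a map $f:Z\to M$ such that $[M]\in f_*H_n(Z;\Z_2)$, every fiber of $p$ is a polyhedron of dimension at most $2$, and $f$ is Lipschitz with area at most $A$ on every fiber. The singular fibers are included, and area is counted with multiplicity.

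\begin{theorem}\label{main}
Suppose $R_h\ge\Lambda_0>0$. Then
\begin{itemize}
\item[(a)] $M$ contains a nonzero stationary integral $2$-varifold of mass at most $C(n)/\Lambda_0$;
\item[(b)] $M$ is sliced with area at most $C(n)/\Lambda_0$.
\end{itemize}
\end{theorem}

In dimension three, area bounds of this kind for min-max surfaces are due to Marques and Neves \cite{MN12}. Liokumovich and Maximo \cite{LM} combined them with the diameter estimate of Gromov and Lawson \cite{GrLa} to foliate $M^3$ by surfaces of controlled area, diameter and genus; see also \cite{LW}. These arguments use that a surface in a $3$-manifold is a hypersurface. Part (b) is the homological form of Gromov's waist conjecture \cite[Conjecture $A_{++}$]{Gr18}, with a polyhedron as parameter space. Trees are needed as parameter spaces already for $n=3$ \cite{Mo}. In higher dimensions, the analogous bound for the \emph{diameter} of fibers was recently proved by OpenAI \cite{OA1}, and bounds for $2$-systoles are known under topological hypotheses \cite{BZ,Stry}. We know of no earlier universal bound for the least area of a minimal surface in terms of scalar curvature when $n\ge4$.

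The same proof gives a width--volume inequality.

\begin{theorem}\label{volume}
If $R_h\ge0$, then {\rm(a)} and {\rm(b)} hold with the bound $C(n)\Vol(M)^{2/n}$.
\end{theorem}

Inequalities of this type were proved under lower Ricci bounds for hypersurfaces in \cite{GAL}, and for curves in $3$-manifolds in \cite{LZ}. Both theorems are cases of the following one.

\begin{theorem}\label{general}
Suppose that $\tau^{n/2}\int_M e^{(\Lambda-R_h)/\tau}\,dv_h\le1$ for some $\Lambda,\tau>0$. Then {\rm(a)} and {\rm(b)} hold with the bound $C(n)/\Lambda$.
\end{theorem}

For Theorem \ref{main} take $\Lambda=\Lambda_0/2$ and $\tau$ small. For Theorem \ref{volume} take $\Lambda=\tau=(e\Vol(M))^{-2/n}$.

We do not prove the strongest form of Gromov's conjecture \cite[\S3.10]{Gr23}, in which $Z=M$ and the fibers also have bounded diameter, and we do not study the regularity of the varifold. The restriction $n\le7$ is used only for the smoothness of $\mu$-bubbles in Lemma \ref{wall}.

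The proof follows a measure of the form $e^{-\sigma}dv$, where $\sigma$ is a spectral lower bound for $-4\Delta+R$. We call it the mass. It controls the area of surfaces obtained by nested $\mu$-bubbles. The main point is that a region of large mass can always be split, at bounded cost, into regions of much smaller mass. To see this we enlarge the metric so as to almost minimize the mass. The resulting metrics satisfy Bochner's inequality asymptotically, and a sharp entropy estimate shows that a heat kernel at time one covers only a bounded mass. Repeated splitting connects the trivial decomposition of $M$ to an arbitrarily fine one through decompositions with controlled $2$-skeleta.

Several ingredients are borrowed. The weighted scalar curvature is Perelman's \cite{Pe}, and the least mass of a metric is a form of the expander entropy of \cite{FIN}. Graph deformations go back to \cite{SY}. Their measure-preserving form, their use one coordinate at a time with telescoping losses, the insertion of collars along walls, and the role of $e^{-\sigma}$ in descent appear in \cite{OA1,OA2}. We use Struwe's monotonicity trick \cite{St} and the semigroup methods of \cite{BGL}; Ge \cite{Ge} applied Fisher information to scalar curvature under a Ricci bound. The passage from skeleta to sweepouts is in the spirit of \cite{NR,NRS}.

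The paper has four further sections. Section 2 collects the graph deformations. Section 3 proves the splitting of mass. Section 4 constructs the controlled skeleta at all scales, and Section 5 deduces Theorem \ref{general}.

\section{Weighted scalar curvature and graphs}

\subsection{Potentials and mass.}
Unless stated otherwise, manifolds are closed and $C,c>0$ depend only on $n$. For a smooth measure $m=e^{-f}dv_g$ put
\[R(g,m)=R_g+2\Delta f-|\nabla f|^2 .\]
Write $\dv_m$ and $\Delta_m$ for the weighted divergence and Laplacian. Then
\begin{equation}\label{change}
R(g,\psi^2m)=R(g,m)-4\Delta_m\psi/\psi .
\end{equation}
A smooth function $\sigma$ is \emph{admissible} for $g$ if
\[\int(4|\nabla\psi|^2+R_g\psi^2)\,dv\ge\int\sigma\psi^2dv\quad\text{for all }\psi .\]
Equivalently, $R(g,m)\ge\sigma$ for some $m$; equivalently, $\int\sigma\,dm\le\int R(g,m)\,dm$ for all $m$. Given also a symmetric $2$-tensor $T\ge0$, we put $P=\tr_gT$ and call
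\[\mu=e^{P-\sigma}dv_g\]
the \emph{mass}. Enlarging $g$ decreases $P$. A \emph{weight} is a function $0<\omega\le1$ with $\log\omega$ $1$-Lipschitz. For a vector-valued map, $|d\rho|$ is the Hilbert--Schmidt norm.

We need one perturbation formula. If $V$ is a vector field with $|V|\le\frac12$ and $g'^{-1}=g^{-1}-V\otimes V$, then
\begin{equation}\label{linear}
R(g',m)-R(g,m)=\tr\big((\nabla V)^2\big)+(\dv_mV)^2+2V(\dv_mV)+E,
\end{equation}
where $|E|\le C|\nabla(V\otimes V)|^2$. Indeed, in coordinates, with $a=g^{-1}$ and $m=e^{-b}dx$,
\[R(g,m)=-\partial_i\partial_ja^{ij}+q(a;\partial a)+2\partial_i(a^{ij}\partial_jb)-a^{ij}\partial_ib\,\partial_jb,\]
where $q$ is quadratic in $\partial a$. Evaluating at the center of $g$-normal coordinates gives \eqref{linear}.

\subsection{Graphs.}
For a smooth function $u$ put $W=(1+|\nabla u|^2)^{1/2}$, $V=\nabla u/W$, $x=|V|$ and $D=\dv_mV$. The metric $g'=g+du^2$ has $g'^{-1}=g^{-1}-V\otimes V$ and $dv_{g'}=Wdv_g$. The squared norm of the second fundamental form of the graph is $S=\tr((\nabla V)^2)\ge0$. The graph identity \cite[\S3]{OA2} says
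\begin{equation}\label{graph}
R(g',m)-R(g,m)=S+D^2+2V(D)+|d\log W|^2_{g'} .
\end{equation}
Note that $V(u)=Wx^2\ge\max(\log W,x^2)$.

Let $\rho$ be smooth and let $\gamma$ be an odd diffeomorphism of an interval onto $\R$ with $\gamma'\ge1$. Then $D=\gamma(u-\rho)$ has a smooth solution; compare \cite[\S3]{OA2}. The functions $\rho\pm t$ are barriers when $\gamma(t)$ is large. At a minimum of $1/W$, the Jacobi equation for vertical translation bounds $V(D)=\gamma'\cdot(Wx^2-V\rho)$ from above by the negative part of the weighted Ricci curvature. This bounds $W$, and the continuity method applies.

\begin{lemma}\label{stretch}
Let $\sigma$ be admissible for $g$, and let $\rho:X\to\R^k$ be smooth. In each of the following cases there are $g'\ge g$, an admissible $\sigma'$ with mass $\mu'$, and a smooth $u:X\to\R^k$ which is $1$-Lipschitz for $g'$, with the stated property.
\begin{itemize}
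\item[(a)] For any $k$ and $A>0$: \quad $e^{|du|^2_{g'}+|u-A\rho|^2}\mu'\le e^{2A\sqrt n(1+|d\rho|_g)}\mu$.
\item[(b)] For $k=1$, $|d\rho|_g\le\lambda$ and $\lambda\ge1$: \quad $|u-\rho|<1$ and $\mu'\le e^{4\lambda^2|d\rho|_g^2}\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $m$ with $R(g,m)\ge\sigma$. For (a), solve $D_i=u_i-A\rho_i$ successively, each time in the graph metric of the previous step. By \eqref{graph} the total gain in $R(\cdot,m)$ is at least
\[\sum_i\big(D_i^2+2W_ix_i^2-2AV_i\rho_i\big).\]
We have $2W_ix_i^2\ge\log W_i+|du_i|^2_{g'}$. Since $\sum V_i\otimes V_i\le g^{-1}$, also $\sum|V_i\rho_i|\le\sqrt n|d\rho|_g$. This gives (a).

For (b) take $\gamma(t)=2\lambda^2\tan2t$, so that $\gamma'=4\lambda^2+\gamma^2/\lambda^2$. The gain is at least $\gamma^2+\gamma'(Wx^2-|d\rho|^2)\ge\log W-4\lambda^2|d\rho|^2$.
\end{proof}

\section{Almost extremal metrics and splitting of mass}

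\begin{proposition}[Splitting]\label{split}
There is $C_0=C_0(n)$ such that for every $\eps\in(0,\frac12)$ there are $K_0(n,\eps)$ and $N\le C_0|\log\eps|$ with the following property. Let $(X^n,g,\sigma,T)$ have mass $\mu$, and let $\omega_\alpha$ be finitely many weights with $\int\omega_\alpha d\mu\le K$, where $K\ge K_0$. Let $a>0$. Then there are $g'\ge g$, an admissible $\sigma'$ with mass $\mu'$, and smooth maps $\xi_\alpha:X\to\R^N$ with $|\xi_\alpha|\le1$, such that
\[\hat\mu=\exp\Big(a\sum_\alpha(|d\xi_\alpha|_{g'}-C_0)_+\Big)\mu'\]
satisfies, for each $\alpha$ and each $B\subset\R^N$ of diameter at most $\frac14$,
\[\int\omega_\alpha\,d\hat\mu\le C_0K,\qquad\int_{\{\xi_\alpha\in B\}}\omega_\alpha\,d\hat\mu\le\eps K .\]
\end{proposition}

The proof occupies this section. After a small change of the weights we may take them smooth, with $|d\log\omega_\alpha|\le2$. Constants written $O(1)$ may depend on the given data, while $C$ and $c$ depend only on $n$.

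\subsection{A minimizing sequence.}
Put $G(t)=t+(t/K)^q$ and $\cE(\mu')=\sum_\alpha G(\int\omega_\alpha d\mu')$. Take $q$ so large that $\cE(\mu')\le\cE(\mu)+1$ forces $\int\omega_\alpha d\mu'\le2K$ for all $\alpha$.

Fix a smooth convex $\zeta$ with $\zeta(y)=0$ for $y\le0$ and $\zeta(y)=y-1$ for $y\ge2$. For $t\in[0,1]$ put $\Psi_t(y)=e^{y+t\zeta(y)}$. Given a smooth reference measure $\mu_1$, write the mass of a pair $(g',\sigma')$ as $e^y\mu_1$ and set $\cE_t(y)=\cE(\Psi_t(y)\mu_1)$. This is a convex increasing functional of $y$. Its differential is the measure
\[m=\beta\,\Psi_t'(y)\mu_1,\qquad\beta=\sum_\alpha b_\alpha\omega_\alpha,\qquad b_\alpha=G'\Big(\int\omega_\alpha\Psi_t(y)d\mu_1\Big)\ge1 .\]
In particular $|d\log\beta|\le2$.

For every $g'\ge g$ there is a $\sigma'$ with $\sigma'=R(g',m)$. To see this, first prescribe the numbers $b_\alpha$. By \eqref{change} the condition is then a semilinear equation for the square root of the density of $m$. Small and large constants are sub- and supersolutions, and the solution is unique and smooth in $b$. It minimizes $\int\beta\Psi_t(y)d\mu_1$, because $\int\sigma''dm\le\int\sigma'dm$ for all admissible $\sigma''$. Now choose $b$ to maximize this minimum minus $\sum G^*(b_\alpha)$, where $G^*$ is the Legendre transform. By convexity the resulting $\sigma'$ minimizes $\cE_t$ for $g'$. We call it the \emph{optimal} potential.

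\begin{lemma}\label{reset}
For all small $\delta>0$ there is a pair $(g_1,\sigma_1)$, $g_1\ge g$, whose mass $\mu_1$ minimizes $\cE$ among such pairs up to $O(\delta)$, and for which $l=\log_+(d\mu_1/dv_{g_1})$ satisfies $l\le C|\log\delta|$ and $\int\omega_\alpha l^2d\mu_1\le CK$ for all $\alpha$.
\end{lemma}

\begin{proof}
Take $(g_0,\sigma_0)$ within $\delta$ of the infimum, with $\sigma_0$ optimal. Put $s=\sigma_0-\tr_{g_0}T$, so that $m=\beta\mu_0=e^{-f}dv_{g_0}$ with $f=s-\log\beta$. Replacing $(g_0,f)$ by $(e^{2v}g_0,f+(n-1)v)$ changes $R$ to
\[e^{-2v}\big(R-(n-1)|dv|^2-2\langle dv,df\rangle\big).\]
Let $0<\kappa\le1$ be smooth with $|d\log\kappa|\le4$. Take $v=\frac1{4n}\log(1+e^{-z})$, where $z=s-\log\kappa$. Then $dv=-b\,dz$ with $0<b\le\min(v,\frac1{4n})$, and $|df-dz|\le6$. Completing the square shows that the new metric has an admissible potential for which $s$ is replaced by $e^{-2v}(s-Cb)$. The logarithm of the ratio of the new mass $\mu_\kappa$ to $\mu_0$ is therefore at most
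\[(1-e^{-2v})s+C\min(1,v)+nv .\]
Since $v\le(1+s_-)/4n$, this is at most $-\min(1,v)$ when $s$ is below a dimensional constant. Otherwise it is at most $C\kappa$. Hence
\[\mu_\kappa\le\big(1+C\kappa-c\min(\delta^{1/3},\kappa e^{-s})\big)\mu_0 .\]
Take $\kappa=\sqrt\delta\,\omega_\alpha/\beta$ and expand $\cE$ at $\mu_0$. The second-order term is $O(\delta^{2/3})$, so almost minimality gives
\[\int\omega_\alpha\min(\delta^{-1/6},e^{-s})\,d\mu_0\le CK .\]
Finally let $(g_1,\sigma_1)$ be the pair obtained with $\kappa=\delta$. It has $\mu_1\le(1+C\delta)\mu_0$ and $l\le C+\min(s_-,|\log\delta|)$. The assertions follow.
\end{proof}

Fix such a pair, with $\delta$ small in terms of the data as specified in Lemma \ref{entropy}, and use $\mu_1$ as the reference measure. Let $e(t)$ be the infimum of $\cE_t$ over pairs with $g'\ge g_1$. It is nondecreasing, and $e(1)-e(0)\le\delta'$ for some positive $\delta'=O(\delta)$, since $\cE_1(0)=\cE(\mu_1)$.

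For each $i\ge2$ choose an interval of length $1/i$ on which $e$ grows by at most $\delta'/i$. Choose $g_i\ge g_1$ within $\delta'/i$ of the infimum at its right endpoint. The minimum of $\cE_t$ for $g_i$ is monotone in $t$ and grows by at most $2\delta'/i$ on the interval. So it has derivative at most $2\delta'$ at some interior point $t_i$. Let $\sigma_i,y_i,m_i,\mu_i$ belong to the optimal potential there. The derivative equals $\partial_t\cE_t(y_i)$, and so
\begin{equation}\label{struwe}
\int\zeta(y_i)\,dm_i=O(\delta).
\end{equation}
Moreover $\cE_{t_i}(y_i)\le e(t_i)+\delta_i$, where $\delta_i=2\delta'/i\to0$. The quantities $m_i(X)$ and $\beta^{\pm1}$ are bounded independently of $i$ and $\delta$.

\begin{lemma}\label{extremal}
For every $g'\ge g_i$ and every smooth measure $m'$ there is $\psi>0$ such that, with $W'=dv_{g'}/dv_{g_i}$ and for all $\tau\in[0,1]$,
\[\int\Big(4|\nabla\psi|^2_{g'}+\big(R(g',m')-R(g_i,m_i)-\log W'\big)\psi^2\Big)dm'+\tau\|\psi^2m'-m_i\|\le\delta_i+O(\tau^2).\]
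Here $\|\cdot\|$ is total variation.
\end{lemma}

\begin{proof}
Let $y^*$ and $m^*=\psi^2m'$ belong to the optimal potential of $g'$ at $t_i$. By \eqref{change}, the integral is at most $\int(y_i-y^*)dm^*$. For $|\vartheta|\le1$, convexity and Taylor's formula give
\[\cE_{t_i}(y^*)+\int(y_i+\tau\vartheta-y^*)dm^*\le\cE_{t_i}(y_i+\tau\vartheta)\le\cE_{t_i}(y_i)+\tau\int\vartheta\,dm_i+O(\tau^2).\]
Take the supremum over $\vartheta$.
\end{proof}

\subsection{An asymptotic Bochner inequality.}
We now drop the index $i$. Functions are sequences, $O(1)$ means bounded in $i$, and $o(1)$ refers to $i\to\infty$. Integrals and norms are taken for $m=m_i$ unless another measure is shown. Write $\Delta=\Delta_m$, $\cP_s=e^{s\Delta}$, $\mathcal R_s=(1-s\Delta)^{-1}$, $\Gamma(v,w)=\langle\nabla v,\nabla w\rangle$ and $\Gamma v=\Gamma(v,v)$.

Call $v$ \emph{regular} if $v$ and $\Delta v$ are uniformly bounded. Integration by parts then gives
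\begin{equation}\label{cacc}
\int\chi^2\Gamma v\le O(1)\int(\chi^2+\Gamma\chi)\quad\text{for all Lipschitz }\chi .
\end{equation}

\begin{lemma}\label{bochner}
\begin{itemize}
\item[(a)] If $v$ is regular and $\eta>0$, then $\Gamma v$ is eventually within $\eta$ in $L^1$ of a sequence bounded in $L^\infty$ and in $H^1$.
\item[(b)] If $v$, $\Delta v$ and $\varphi\ge0$ are regular, then
\[\int\Big(\tfrac12\Delta\varphi\,\Gamma v-\varphi\,\Gamma(v,\Delta v)+\varphi\,\Gamma v\Big)\ge-o(1).\]
\end{itemize}
\end{lemma}

\begin{proof}
For regular $v$ we have $\int\Gamma(v-\mathcal R_sv)=O(s)$, so in (a) too we may assume that $\Delta v$ is regular. We may also assume $\varphi_0\le\varphi\le1$ for a constant $\varphi_0>0$.

\textbf{1. The deformation.} Let $\epsilon=\delta_i^{1/4}$, and let $k$ and then $k'$ be large constants. Put
\[f=v-\Delta v/k,\qquad b=k'(f^2+\varphi^2),\qquad m'=e^{-\epsilon^2b}m .\]
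With the notation of Section 2.2 for $(g,m')$, solve $D=k(u-\epsilon f)$. By the maximum principle $|u|\le\epsilon\max|f|$. Hence
\[D=O(\epsilon),\qquad\int Wx^2dm'=-\int uD\,dm'=O(\epsilon^2).\]
Choose $\vartheta=\vartheta(x)\in[0,1]$ with $\vartheta=0$ for $x\le\epsilon^{3/4}$, $\vartheta=1$ for $x\ge\epsilon^{1/2}$, and $|x\vartheta'|=o(1)$. Define
\[\Phi=\varphi+(1-\varphi)\vartheta,\qquad g'^{-1}=g^{-1}-\Phi\,V\otimes V .\]
By convexity $\log W'\le\Phi\log W\le\Phi Wx^2$. Put $E=1_{\{x\le\sqrt\epsilon\}}(|\nabla V|^2+x^2\Gamma\varphi)$. Use \eqref{graph} where $x\ge\sqrt\epsilon$, and \eqref{linear} for $\sqrt\Phi\,V$ elsewhere. This gives
\[R(g',m')-R(g,m')\ge\Phi\big(S+D^2+2V(D)\big)+D\,V\Phi+(\nabla_VV)\Phi+\dv_{m'}\big((V\Phi)V\big)-o(1)E .\]
Also $R(g,m')-R(g,m)=2\epsilon^2\Delta b-\epsilon^4\Gamma b$.

Multiply by $\psi^2$, with $\psi$ from Lemma \ref{extremal}, and integrate. We have $\nabla V=W^{-1}(1-V\otimes V)\nabla^2u$. So on $\{x\le\frac12\}$ we have $S\ge c|\nabla V|^2$ and $\nabla_VV=\frac12\nabla x^2+O(x^3|\nabla V|)$. Consequently, with $Z=\frac12(1-\vartheta)x^2$,
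\[(\nabla_VV)\Phi=\Gamma(Z,\varphi)+o(1)E,\qquad D\,V\Phi=(1-\vartheta)D\,V\varphi+o(1)(\epsilon^2+E).\]
Integrate $\Gamma(Z,\varphi)$ and the divergence by parts. The terms containing $\nabla\psi$ are supported in $\{x\le\sqrt\epsilon\}$ and are bounded there by $C\sqrt\epsilon(\Gamma\psi+E\psi^2)$. By \eqref{cacc} with $\chi=\psi\min(x,(\frac12-x)_+)$,
\[\int E\psi^2\le O(1)\int_{\{x\le1/2\}}\big(\Gamma\psi+|\nabla V|^2\psi^2+x^2\psi^2\big).\]
Thus the errors can be absorbed, and the integral in Lemma \ref{extremal} is at least
\begin{equation}\label{lower}
c\varphi_0\int_{\{x\le1/2\}}(\Gamma\psi+|\nabla V|^2\psi^2)\,dm'+\int J\psi^2dm',
\end{equation}
where
\begin{align*}
J={}&\Phi\big(D^2+(2k-1)Wx^2-2k\epsilon Vf\big)+(1-\vartheta)\big(D\,V\varphi-\tfrac12x^2\Delta\varphi\big)\\
&+2\epsilon^2\Delta b-o(1)\big(x^2+\epsilon^2(1+\Gamma f+\Gamma\varphi)\big).
\end{align*}
Since $\Delta b=2k'(\Gamma f+\Gamma\varphi)+O(1)$, we can choose $k$ and then $k'$ so that $J\ge-O(\epsilon^2)$ pointwise. Lemma \ref{extremal}, first with small fixed $\tau$ and then with $\tau=0$, now gives
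\begin{equation}\label{apriori}
\|\psi^2m'-m\|\to0,\qquad\int_{\{x\le1/2\}}(\Gamma\psi+|\nabla V|^2\psi^2)=O(\epsilon^2),\qquad\int J\psi^2dm'\le\epsilon^4 .
\end{equation}

\textbf{2. Convergence.} Let $w=u/\epsilon$. Let $\chi$ be $\min(\psi,1)$ times a fixed cutoff function of $x/\sqrt\epsilon$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Then $\chi\to1$ in measure, and
\[\int\Gamma\chi=O(\epsilon),\qquad\int\chi^2|\nabla^2w|^2=O(1).\]
On $\spt\chi$ we have $W=1+O(\epsilon)$ and $|\nabla w|\le2\epsilon^{-1/2}$. Subtract the equations
\[\dv_{m'}(\nabla w/W)=k(w-f),\qquad\Delta_{m'}v=k(v-f)-\epsilon^2\Gamma(b,v),\]
and test with $\chi^2(w-v)$. Since $w$ is bounded and $\nabla w/W$ is bounded in $L^2$,
\[\int\chi^2\big(\Gamma(w-v)+(w-v)^2\big)\to0 .\]
Testing the first equation with $\chi^2w\,\Gamma w$ gives
\[\int\chi^2(\Gamma w)^2\le O(1)\int\big(\chi^2\Gamma w\,(1+|\nabla^2w|)+\chi|\nabla\chi||\nabla w|^3\big)\le O(1)\|\chi\Gamma w\|_2 .\]
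So $\chi\Gamma w$ is bounded in $L^2$. By \eqref{cacc}, $\int(1-\chi)^2\Gamma v\to0$. It follows that $\Gamma v$ is within $o(1)+O(1/L)$ in $L^1$ of $\chi^2\min(\Gamma w,L)$. This proves (a).

We have also shown that $w-v$ and $V/\epsilon-\nabla v$ tend to zero in measure. Hence so does $J/\epsilon^2-J_0$, where
\[J_0=\varphi\big((\Delta v)^2+2\Gamma(v,\Delta v)-\Gamma v\big)+\Delta v\,\Gamma(v,\varphi)-\tfrac12\Gamma v\,\Delta\varphi+2\Delta b .\]
By (a), $J_0$ is uniformly integrable. The lower bound on $J$ and \eqref{apriori} therefore give $\int J_0\le o(1)$. This is (b), because $\int\dv_m(\varphi\,\Delta v\,\nabla v)=0$.
\end{proof}

\begin{lemma}\label{fisher}
Fix $s>0$. For uniformly bounded $f$, the positive part of $2se^{-2s}\Gamma\cP_sf-\cP_s(f^2)$ tends to zero in $L^1$. Let $(\eta_a)$ be a partition of unity with a fixed number of members, uniformly bounded below. Put $p_a=\cP_s\eta_a$ and $I_s=\sum\Gamma p_a/p_a$. Then $(I_s-ne^{2s}/2s)_+\to0$ in $L^1$.
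\end{lemma}

\begin{proof}
Let $v,\varphi$ be as in Lemma \ref{bochner}(b). By that lemma, $e^{2t}\int\cP_t\varphi\,\Gamma\cP_{s-t}v$ is nondecreasing in $t$ up to $o(1)$. Therefore
\[\int\varphi\big(\cP_s(v^2)-(\cP_sv)^2\big)=2\int_0^s\!\!\int\cP_t\varphi\,\Gamma\cP_{s-t}v\,dt\ge2se^{-2s}\int\varphi\,\Gamma\cP_sv-o(1).\]
Apply this to $v=\mathcal R_r^2f$ and $\varphi=\mathcal R_r\varphi_1$, where $0\le\varphi_1\le1$ is arbitrary. Note that $v^2\le\mathcal R_r^2(f^2)$. As $r\to0$, the operator $\cP_s\mathcal R_r^2$ converges to $\cP_s$ from $L^2$ to $H^1$, uniformly in $i$. By Lemma \ref{bochner}(a), $\limsup_i\|(\mathcal R_r-1)\Gamma\cP_sf\|_1\to0$ as well. The first assertion follows.

Apply it to $f=\sum c_a\eta_a$, for which $\cP_s(f^2)\le\sum c_a^2p_a$, with $(c_a)$ in a fine finite net. We find that the matrix $\Gamma(p_a,p_b)/\sqrt{p_ap_b}$ has norm at most $e^{2s}/2s$, up to $o(1)$ in $L^1$. Its rank is at most $n$, and its trace is $I_s$.
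\end{proof}

\subsection{Entropy.}
Fix $\alpha$ and put $\theta=\omega_\alpha/\beta$ and $\nu=\theta m$. Then $\nu\ge\omega_\alpha\mu_i$, $\nu(X)\le4K$ and $|d\log\theta|\le4$. By the weighted energy estimate \cite{Da}, $\cP_s$ has norm at most $C$ on $L^2(\theta m)$ and on $L^2(\theta^3m)$ for $s\le2$. In particular
\begin{equation}\label{transfer}
\int\cP_sf\,d\nu\le C\Big(K\int f^2d\nu\Big)^{1/2},\qquad\int\theta\,\cP_1(\theta^{-1})\,d\nu\le CK .
\end{equation}

For a partition of unity as above, let $p^s=(\cP_s\eta_a)_a$ and $H_s=-\sum p^s_a\log p^s_a$. Then $(\partial_s-\Delta)H_s=I_s$. So, with $\KL(p|q)=\sum p_a\log(p_a/q_a)$,
\begin{equation}\label{kl}
\cP_t\big[\KL(p^s(\cdot)\,|\,p^{s+t}(x))\big](x)=(H_{s+t}-\cP_tH_s)(x)=\int_0^t\cP_{t-t'}I_{s+t'}(x)\,dt' .
\end{equation}

Let $F$ be an isometric embedding of $(X,g_1)$ in the unit ball of a Euclidean space. Since $g_i\ge g_1$, we have $\Gamma F\le n$. Take $r$ small, a maximal $r$-separated set $\{z_a\}$ in $F(X)$, and the partition of unity with $\eta_a$ proportional to $e^{-|F-z_a|/r}$. It does not depend on $i$. For small $r$ the normalizing sum lies in $[c,C]$, $\sum\eta_a|F-z_a|\le Cr$, and $v_a:=\int\eta_a\,dv_{g_1}\le Cr^n$. Put $\nu_a=\int\eta_ad\nu$ and
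\[\cN=H_1+\sum_ap^1_a\log\nu_a+\log\theta-\cP_1\log\theta .\]

\begin{lemma}\label{entropy}
If $\delta$ was chosen small enough, then $\int\cN_+\,d\nu\le CK$ for large $i$. For such $i$, every probability vector $q$ and every $L>0$,
\[\nu\{\KL(p^1|q)\le L\}\le e^{2L}+CK/L .\]
\end{lemma}

\begin{proof}
We have $H_{r^2}(x)\le-\sum p_a^{r^2}(x)\log\eta_a(x)\le C+r^{-1}\cP_{r^2}|F-F(x)|(x)$. Apply the spectral inequality $\int\cP_s|f-f(x)|^2(x)\,dm(x)\le2s\int\Gamma f$ to $f=\sqrt\theta F$ and to $f=\sqrt\theta$. This gives $\int H_{r^2}^2d\nu\le CK$. By \eqref{kl}, Lemma \ref{fisher} and \eqref{transfer},
\[\int(H_1+n\log r)_+\,d\nu\le CK+o(1).\]

Next, $\log\nu_a\le n\log r+C+l_a$, where $l_a=\log_+(\nu_a/v_a)$. Write $\nu=\nu'+\nu''$, where $\nu'$ is the restriction to $\{y_i\le2\}$. By Lemma \ref{reset} and \eqref{struwe},
\[\int\log_+^2\frac{d\nu'}{dv_{g_1}}\,d\nu'\le CK,\qquad\int\Big(1+\log_+\frac{d\nu''}{dv_{g_1}}\Big)d\nu''=O(\delta|\log\delta|).\]
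By Jensen's inequality, $\sum\nu_al_a^2\le CK$ over the labels with $\nu'_a\ge\nu_a''$, and $\sum\nu_al_a=O(\delta|\log\delta|)$ over the others. Use \eqref{transfer} for the first group, and $\theta^{\pm1}=O(1)$ for the second. We get $\int\sum p^1_al_a\,d\nu\le CK$ once $\delta$ is small. Finally $\log\theta-\cP_1\log\theta\le\theta\,\cP_1(\theta^{-1})$. This proves the first assertion.

Let $B=\{\KL(p^1|q)\le L,\ \cN\le L\}$, and let a bar denote the $\nu$-average over $B$. The log-sum inequality, applied to the heat kernel, gives
\[\sum_a\bar p^1_a\log(\bar p^1_a/\nu_a)\le\overline{\log\theta-\cP_1\log\theta}-\log\nu(B).\]
Hence $L\ge\overline{\KL(p^1|\bar p^1)}\ge\log\nu(B)-\overline{\cN}$, so $\nu(B)\le e^{2L}$. Markov's inequality for $\cN_+$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Put $L=\frac14\log K$, and let $\eta(K)$ denote quantities that depend only on $n,K$ and tend to zero as $K\to\infty$. Throughout, $i$ is large.

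The map $p^1$ takes values in a fixed compact set of positive probability vectors. Take a partition of unity on this set, so fine that $\KL(\cdot|q)$ oscillates by less than $1$ on each support for all $q$ in the set. Compose it with $p^1$, and mix in the uniform distribution with coefficient $1/L$. This gives a new partition $(\eta'_b)$. Put $p'=\cP_1\eta'$ and $F'=(\sqrt{p'_b})_b$, a map to a unit sphere.

For $x\in X$ let $B_x$ be the set of labels whose support meets $\{\KL(\cdot|p^2(x))\le L-1\}$. By \eqref{kl}, Lemma \ref{fisher} and Markov's inequality, $p'(x)$ gives the complement of $B_x$ probability at most $C/L$, up to $o(1)$ in $L^1$. By Lemma \ref{entropy} and \eqref{transfer}, $\int p'(x')(B_x)\,d\nu(x')\le\eta(K)K$. Since
\[\langle F'(x),F'(x')\rangle\le\sqrt{p'(x)(B_x^c)}+\sqrt{p'(x')(B_x)},\]
the integral of the left side for $\nu\otimes\nu$ is at most $\eta(K)K^2$. By the bound for $\cP_\tau$ on $L^2(\nu)$, the same is true of
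\[\kappa(x,x')=\langle\cP_\tau F'(x),\cP_\tau F'(x')\rangle,\qquad\tau\le1 .\]
On the other hand $|\sqrt p-\sqrt q|^2\le\KL(p|q)$. So \eqref{kl} for $\eta'$ gives $\kappa(x,x)\ge1-C\tau$, up to $o(1)$ in $L^1$. Fix $\tau=\tau(n)$ so that $\kappa(x,x)\ge\frac12$ off a set of measure $o(1)$.

For a standard Gaussian vector $\mathbf g$ let $\xi=\cP_\tau\sin\langle\mathbf g,F'\rangle$. For unit vectors $e,e'$ we have $\mathbb E\sin\langle\mathbf g,e\rangle\sin\langle\mathbf g,e'\rangle=\exp(-1)\sinh\langle e,e'\rangle$. Thus $\mathbb E(\xi(x)-\xi(x'))^2\ge\frac14$ whenever $\kappa(x,x),\kappa(x',x')\ge\frac12$ and $\kappa(x,x')\le\frac1{10}$. Let $\xi_\alpha$ consist of $N$ independent copies of $\xi$, divided by $\sqrt N$. By Hoeffding's inequality some choice satisfies
\[\nu\otimes\nu\{|\xi_\alpha(x)-\xi_\alpha(x')|\le\tfrac13\}\le(16e^{-cN}+\eta(K))K^2 .\]
For $N\approx C|\log\eps|$ and large $K$, sets of diameter $\frac13$ therefore have preimages of measure at most $\eps K/3$. Replace $\xi_\alpha$ by $\mathcal R_s\xi_\alpha$, with $s$ small and independent of $i$. The new map is regular and uniformly $L^2$-close to the old one. So preimages of sets of diameter $\frac14$ have measure at most $\eps K/2$. It is still of the form $\cP_\tau f$ with $|f|\le1$. By Lemma \ref{fisher},
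\[Y=\sum_\alpha(|d\xi_\alpha|-C_0)_+\to0\quad\text{in }L^1 .\]

Finally solve $(k-\Delta)\chi=aY/2$. For any $\eta>0$ we have $aY/2\le\eta\Delta\sum|\xi_\alpha|^2+O(1)$. By the maximum principle, $0\le\chi\le1$ for a large fixed $k$. Also $\chi\to0$ in $L^1$. By \eqref{change},
\[R(g_i,(1+\chi)^2m)\ge\sigma_i+aY-4k\chi .\]
Take $g'=g_i$, and let $\sigma'$ be a close smooth minorant of the right side. Then $\hat\mu$ is as close to $\mu_i$ in total variation as we wish.
\end{proof}

\section{$\mu$-bubbles and two-dimensional skeleta}

In Sections 4.1--4.3, $P$ is a fixed smooth function. It and the weights are pulled back under all the maps that occur. Constants may depend on the stated Lipschitz bounds, tolerances and numbers of functions, but on nothing else.

\subsection{Walls.}
For a compact manifold with boundary $\Omega$, with outward mean curvature $H$, put
\[\cF_\Omega(\psi)=\int_\Omega(4|\nabla\psi|^2+R_g\psi^2)+2\int_{\partial\Omega}H\psi^2 .\]

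\begin{lemma}\label{wall}
Let $(S,g,\sigma)$ be closed of dimension between $1$ and $7$, with mass $\mu$. Let $F:S\to\R$ be Lipschitz and $\delta>0$. There are a smooth $w>0$ and a smooth closed hypersurface $\Sigma$, possibly empty, dividing $S$ into $\Omega_+\subset\{F>-\delta\}$ and $\Omega_-\subset\{F<\delta\}$, such that, with $\sigma_1=P-\log w-C$:
\begin{itemize}
\item[(a)] $\int_S\omega w+\int_\Sigma\omega w\le C\int\omega\,d\mu$ for every weight $\omega$;
\item[(b)] $\sigma_1$ is admissible on $\Sigma$;
\item[(c)] $\cF_{\Omega_\pm}(\psi)\ge\int_{\Omega_\pm}\sigma_1\psi^2+2\int_\Sigma\psi^2$ for all $\psi$.
\end{itemize}
\end{lemma}

\begin{proof}
Solve $R(g,w\,dv)=P-\log w$ by constant sub- and supersolutions. Test the admissibility of $\sigma$ with $\psi^2=\omega w$. This gives $\int\omega w\log(we^{\sigma-P})\le\int\omega w$. By Jensen's inequality $\int\omega w\le e\int\omega\,d\mu$.

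We may take $F$ smooth. Let $\gamma=b\tan(\pi F/2\delta)$, extended by $\pm\infty$, with $b$ so large that $2|\nabla\gamma|\le\gamma^2+C$. Let $\Omega_+$ minimize the $\mu$-bubble functional $\int_{\partial\Omega}w-\int_\Omega\gamma w$, normalized by a reference region. The minimizer exists and has smooth boundary $\Sigma\subset\{|F|<\delta\}$. Its second variation says that $R(g,w\,dv)+\gamma^2-2|\nabla\gamma|$ is admissible on $\Sigma$; see \cite[\S3]{CL} and \cite[\S2]{BZ}. This gives (b).

Compare $\Omega_+$ with $\Omega_+\setminus\{f>t\}$ and integrate in $t$. For Lipschitz $f\ge0$ supported in $\{\gamma\le1\}$ we get
\begin{equation}\label{trace}
\int_\Sigma fw\le\int_{\Omega_+}(|\nabla f|+\gamma f)w .
\end{equation}
The same holds for $\Omega_-$ and $-\gamma$. Taking $f=\omega\min(1,(1\mp\gamma)_+)$ proves (a).

For (c) write $\psi=\chi\sqrt w$. Since $H+\partial_\nu\log w=\gamma$ on $\Sigma$,
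\[\cF_{\Omega_+}(\psi)=\int_{\Omega_+}\big(4|\nabla\chi|^2+(P-\log w)\chi^2\big)w+2\int_\Sigma\gamma\chi^2w .\]
Apply \eqref{trace} to $a\chi^2$, where $a=(1-\gamma)_+$. As $a^2+2\gamma a+2|\nabla a|\le C$, we obtain $2\int_\Sigma a\chi^2w\le\int_{\Omega_+}(4|\nabla\chi|^2+C\chi^2)w$. Now use $\gamma+a\ge1$. The other side is symmetric.
\end{proof}

We record two consequences. If $\dim S=1$, then (b) says that $w\ge c$ at each point of $\Sigma$. If $\dim S=2$, then (c) with $\psi=1$ and Gauss--Bonnet give, for each component $\Omega$ of $\Omega_+$,
\begin{equation}\label{gb}
\int_\Omega P\le4\pi\chi(\Omega)+C\int_\Omega w .
\end{equation}

\subsection{Collars.}
A \emph{modification} of $(X^n,g,\sigma)$ is a closed $(X',g',\sigma')$ with a smooth $1$-Lipschitz map $\pi:X'\to X$ of mod $2$ degree one, such that $\int\omega\,d\mu'\le C\int\omega\,d\mu$ for every weight $\omega$ on $X$.

\begin{lemma}\label{flag}
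Let $F:X\to\R^k$ be Lipschitz, with $k\le n+1$, and let $\delta>0$. There are a modification $X'$, a $C$-Lipschitz $F':X'\to\R^k$ with $|F'_i-F_i\pi|\le\delta$, a constant $r>0$, and a closed $(n-k)$-manifold $S$ with a smooth $1$-Lipschitz map to $X$, such that:
\begin{itemize}
\item[(a)] on $\{\max|F'_i|<r\}$ the map $\pi$ factors through a $1$-Lipschitz map to $S$;
\item[(b)] $S$ has an admissible potential with $\int_S\omega\,d\mu_S\le C\int\omega\,d\mu$ for every weight.
\end{itemize}
For $k=n+1$, $S$ is empty.
\end{lemma}

\begin{proof}
Suppose that after $j$ steps we have a modification containing a Riemannian product $S_j\times B^j$, where $S_j$ satisfies (b) and $B^j$ is a Euclidean ball of definite radius with coordinates $z$. Suppose that $\pi$ factors through $S_j$ there. Suppose also that $\{|F'_i|<r_j,\ i\le j\}$ lies in this product, and that $F'_i$ is a definite multiple of $z_i$ there. We start with $S_0=X$.

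Apply Lemma \ref{wall} to $F_{j+1}$ on $S_j$, with tolerance $\delta/3$. If $\dim S_j=0$, simply divide the points according to the sign of $F_{j+1}$. Near $\Sigma$ the metric of $S_j$ is $dt^2+g_t$. Fix $\ell(z)\ge0$, supported in $\frac12B^j$, equal to a positive constant near $0$, and small in $C^2$. For small $\epsilon$ put
\[\mathsf D=\{(y,z):|y|\le\epsilon+\ell(z)\},\qquad g_{\mathsf D}=dy^2+dz^2-d\ell^2 .\]
Both faces of $\mathsf D$ are isometric to $B^j$ through $z$. They have $|2H|\le1$, and $\mathsf D$ has bounded curvature. Let $t=\epsilon\kappa y/(\epsilon+\ell)$. Here $\kappa$ is a fixed cutoff, equal to $0$ near the origin and to $1$ outside a compact subset of $\{|y|<\ell\}$. Since $|d\ell|^2\le C\ell$, we have $|dt|\le1$ for small $\epsilon$. Replace the slab $\{|t|\le\epsilon\}\times B^j$ by
\[(\Sigma\times\mathsf D,\ g_{t(y,z)}+g_{\mathsf D}).\]
Nothing changes outside $\spt\ell$. We obtain a piecewise smooth Lipschitz metric, for which the projection to $S_j$ is $1$-Lipschitz.

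For such a metric the distributional form $\int(4|\nabla\psi|^2+R\psi^2)$ is the sum of the forms $\cF$ of the pieces; compare \cite{Mi}. Let $\psi$ have compact support over $B^j$. On the two outer pieces, Lemma \ref{wall}(c) holds for small $\epsilon$ with $\sigma_1-1$ in place of $\sigma_1$ and with boundary coefficient $1$. On $\Sigma\times\mathsf D$, integrate the term containing $\Delta t$ by parts and use Lemma \ref{wall}(b). The form of this piece is at least
\[\int\big(\sigma_1-C-C_\Sigma|dt|^2\big)\psi^2-\int_{\partial}\psi^2,\]
where $C_\Sigma$ depends on the geometry near $\Sigma$ but not on $\epsilon$. The boundary terms cancel. The term $C_\Sigma|dt|^2$ is bounded and tends to zero where $\ell>0$, while the part of $\mathsf D$ over $\{\ell=0\}$ has volume $O(\epsilon)$. So its effect on the mass disappears as $\epsilon\to0$.

Now combine this potential with the previous one, using a fixed partition $\chi_1(z)^2+\chi_2(z)^2=1$ that varies only outside $\frac12B^j$. This lowers the potential by at most $C$. By Lemma \ref{wall}(a), weighted masses grow by a bounded factor. Near the origin of $\mathsf D$ we have a product $\Sigma\times B^{j+1}$; put $S_{j+1}=\Sigma$. Mollify the metric and the projection away from this product. The metrics converge in $W^{1,p}$ for all finite $p$, so the forms converge in norm on $H^1$, and lowering the potential by $1$ keeps it admissible. A rescaling by a factor close to $1$ restores the Lipschitz constant of $\pi$.

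Finally let $\tilde F$ equal $\max(F_{j+1},\delta/3)$ over $\Omega_+$, $\min(F_{j+1},-\delta/3)$ over $\Omega_-$, and $\delta y/3(\epsilon+\ell)$ on $\Sigma\times\mathsf D$. Let $F'_{j+1}$ interpolate between $\tilde F$ near $z=0$ and $F_{j+1}$, within the region where $\ell$ is a positive constant. Pull back the earlier $F'_i$. This completes the induction.
\end{proof}

\subsection{Tame complexes.}
A \emph{complex} will mean a space $Y$ built from finitely many \emph{atoms} as follows. Start with points. Attach arcs to them, and add disjoint circles. Then attach compact connected surfaces by Lipschitz maps of their boundaries, which may be empty. Each surface atom is given a nonnegative number, its \emph{size}. We say that $Y$ is \emph{$A$-tame} if
\begin{itemize}
\item it has at most $A$ arcs, and each surface atom has size at most $A$;
\item the sum of $\text{size}+|\chi|$ over the surface atoms with $\chi\le0$ is at most $A$.
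\end{itemize}
The number of discs and spheres is not restricted. Subcomplexes of $A$-tame complexes are $A$-tame.

For $F=(F_1,\dots,F_k)$ let $N_q(F,r)$ be the set where at least $n-q$ of the numbers $|F_i|$ are less than $r$.

\begin{lemma}\label{tube}
Let $P\ge0$, and let $F:X\to\R^k$ be Lipschitz, with $k>n$. There are a modification $X'$, a $C$-Lipschitz $F'$ with $|F'_i-F_i\pi|<1$, a constant $r\in(0,1)$, a complex $Y$, and Lipschitz maps $\iota:Y\to X$ and $\varpi:N_2(F',r)\to Y$ with $\pi=\iota\varpi$, such that:
\begin{itemize}
\item[(a)] $N_{-1}(F',r)=\emptyset$;
\item[(b)] if $x\in N_2(F',r)$ and $\pm F'_i(x)>-r$, then $\iota$ maps the smallest subcomplex containing $\varpi(x)$, which is connected, into $\{\pm F_i>-1\}$;
\item[(c)] let $Y(O)$ be the largest subcomplex mapped by $\iota$ into a set $O$. If a weight $\omega$ equals $1$ on $O$, then $Y(O)$ is $C(1+\int\omega\,d\mu)$-tame, the size of an atom being $\int P$.
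\end{itemize}
\end{lemma}

\begin{proof}
For $q=-1,0,1,2$ in turn, and for each index set $I$ with $|I|=n-q$ in turn, apply Lemma \ref{flag} to the current functions $F_i$, $i\in I$. Call the resulting $q$-manifold $S_I$. Choose the tolerances so that the total change of the functions after any step is less than a hundredth of every width obtained so far, and so that all widths and the overall change are below $\frac1{10}$. The number of steps is bounded. Let $r_q$ be half the least width obtained at stage $q$, and arrange $r_q\le r_{q-1}/100$. Stage $-1$ gives (a).

We construct the $q$-skeleton of $Y$, and a map $\varpi_q$ to it from the set $N_q(\cdot,r_q)$ at the end of stage $q$. The $0$-skeleton is the disjoint union of the finite sets $S_I$. For $q\ge1$ apply Lemma \ref{wall} on $S_I$ to $\min_{i\notin I}|F_i|-r_{q-1}/2$, with tolerance $r_{q-1}/10$. The components of $\Omega_+$ are the new atoms. The region $\Omega_-$ maps into the domain of $\varpi_{q-1}$, and we attach the atoms by that map.

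On $\{|F_i|<r_q,\ i\in I\}$ define $\varpi_q$ by projecting to $S_I$ and then applying the identity on $\Omega_+$ and $\varpi_{q-1}$ on $\Omega_-$. A point lying in two such sets projects to $\Omega_-$ both times. Both definitions then give the pullback of $\varpi_{q-1}$, so they agree. Put $\varpi=\varpi_2$ and $r=r_2$.

On an atom of $S_I$, the functions with $i\in I$ are smaller than $r_{q-1}/10$ in absolute value. Each other function has constant sign and absolute value at least $r_{q-1}/3$. This gives (b) by induction on $q$. Part (c) follows from Lemma \ref{wall}(a) and the two consequences recorded after its proof.
\end{proof}

\subsection{Induction on scales.}
Assume the hypothesis of Theorem \ref{general}, and scale so that $\tau=1$. Constants are again dimensional.

An \emph{arrangement} $\cA$ on $X$ is a finite family of smooth functions whose zero sets are regular and in general position. Its \emph{faces} are the closures of the components of the sets on which the signs $+,0,-$ of all the functions are fixed. The $n$-faces are its \emph{cells}.

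\begin{definition}
Let $\phi:X\to M$ be smooth. An \emph{$A$-model} is an arrangement $\cA$ together with a complex $Y$, Lipschitz maps $\varpi$ from the $2$-skeleton of $\cA$ to $Y$ and $\phi_Y:Y\to M$ with $\phi=\phi_Y\varpi$, and, for each cell $c$, an $A$-tame subcomplex $Y_c$ containing the image of the $2$-skeleton of $c$. The size of an atom is $\Lambda$ times the area of $\phi_Y$ on it.

A \emph{morphism} $(\cA',Y')\to(\cA,Y)$ requires $\cA\subset\cA'$. It is a Lipschitz map $\lambda:Y'\to Y$ such that $\phi_Y\lambda=\phi_{Y'}$, $\lambda\varpi'=\varpi$ on the $2$-skeleton of $\cA$, and $\lambda(Y'_{c'})\subset Y_c$ whenever $c'\subset c$.
\end{definition}

\begin{proposition}\label{scales}
There is $A_0=A_0(n)$ such that for every $\delta>0$ there are a closed $X^n$, a map $\phi:X\to M$ of mod $2$ degree one, and a finite zigzag of morphisms of $A_0$-models with the following ends. The first arrangement has empty zero sets. In the last model, every set $\phi(c)\cup\phi_Y(Y_c)$ has diameter at most $\delta$.
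\end{proposition}

\begin{proof}
We choose a large integer $A=A(n)$ below, and put $\eps=e^{-A^2}$ and $K=\max(1,K_0(n,\eps))$. Until then, constants do not depend on $A$. A \emph{state at level $j$} consists of:
\begin{itemize}
\item $(X,g,\sigma)$ and a smooth $1$-Lipschitz $\phi:X\to M$ of degree one, with the mass defined by $T=(\Lambda/n+j)\phi^*h$;
\item smooth $1$-Lipschitz functions $\rho_0,\dots,\rho_n$ with $\max\rho_i\ge10$;
\item a partition of each $\{\rho_i>-10\}$ into finitely many open \emph{pieces} $U$, with weights $\omega_U$ equal to $1$ on $U$ and satisfying $\int\omega_Ud\mu\le K$.
\end{itemize}
At level $0$ take $X=M$, $\sigma=R_h$, $\rho_0=10$, the other $\rho_i=-10$, and $\omega=1$. We pass from level $j$ to level $j+1$ in four steps. The current mass is always called $\mu$, and all data are pulled back under modifications.

\textbf{1. Stretching.} Apply Proposition \ref{split} with $a=2\sqrt nA$. For a piece $U$ of $\{\rho_i>-10\}$ let $U^\circ=U\cap\{\rho_i\ge-5\}$. Let $\chi_U$ be a cutoff function of $\rho_i$, supported in $U$ and equal to $1$ on $U^\circ$. The map $\xi=(\chi_U\xi_U)_U$ satisfies $|d\xi|\le C+\sum(|d\xi_U|-C_0)_+$.

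Apply Lemma \ref{stretch}(a) to $\xi$ with amplitude $A$. Then apply it $A$ more times, with amplitude $2$, each time to the previous output. Each of these later steps costs a bounded factor, since $4\sqrt n|du|\le|du|^2+4n$. Let $u=(u_U)$ be the last output, and put $L=A2^A$. If $e_0,\dots,e_A$ are the successive displacements, then $A|u/L-\xi|\le\sum2^{-l}e_l\le2(\sum e_l^2)^{1/2}$.

Next apply Lemma \ref{stretch}(b) to $2\rho_i$, then to twice the output, and so on, $A$ times for each $i$. This produces $1$-Lipschitz functions within $2^A$ of $2^A\rho_i$. At this point
\begin{equation}\label{price}
\mu\le\exp\big(C_1A-\tfrac14A^2|u/L-\xi|^2\big)\hat\mu ,
\end{equation}
and the $A^2$-neighborhood of $U\cap\{\rho_i>-1\}$ lies in $U^\circ$.

\textbf{2. A finer cover.} For each $U$ take a cubical grid of mesh $L/(20\sqrt N)$ in $\R^N$. At a point $x$, consider the distances from the $N$ coordinates of $u_U(x)$ to the corresponding grid walls, and let $d(x)$ be the $k$-th smallest. Recall that $N\le CA^2$. For a random translate of the grid, $d(x)\le A^2$ has probability at most $(CA^42^{-A})^k$. So we can fix $k=k(C_1)$, and translate the grid, so that for large $A$
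\[\mu(U^\circ\cap\{d\le A^2\})\le e^{-2A}K .\]
Let $O$ range over the intersections of $U\cap\{\rho_i>-1\}$ with $\{d<3\}$ and with the sets $\{d>1,\ \dist_\infty(u_U,B)<1\}$, where $B$ is a grid cube. Taken over all $U$, these sets form a finite cover of multiplicity at most $k_1=(n+1)(2^k+1)$. Every open unit ball lies in one of them.

Let $O^+$ be the $(A^2-3)$-neighborhood of $O$. For a set of the first kind, $\mu(O^+)\le e^{-2A}K$. For a set of the second kind, $u_U(O^+)$ has diameter at most $L/10$. So the part of $O^+$ where $|u/L-\xi|\le\frac1{20}$ is mapped by $\xi_U$ to a set of diameter at most $\frac14$. By \eqref{price}, $\mu(O^+)\le Ce^{C_1A-cA^2}K$. Define
\[\omega_O=\omega_U\exp\big(-\min(\dist(\cdot,O),A^2-3)\big).\]
The second factor varies only where $\omega_U=1$, so $\omega_O$ is a weight. It equals $1$ on $O$, and for large $A$
\begin{equation}\label{gain}
\int\omega_O\,d\mu\le e^{-A}K .
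\end{equation}

\textbf{3. Reducing the number of functions.} Call a family $(G_i)$ \emph{subordinate} if $\max G_i\ge3$ and each component of each $\{G_i>-3\}$ lies in one set $O$. At each point arrange the numbers $\min(1,\dist(\cdot,X\setminus O))$ as $b_1\ge b_2\ge\dots$, padded with zeros. Then $b_1=1$ and $b_{k_1+1}=0$. Where $b_i>b_{i+1}$, the collection of the $i$ largest is locally constant. Hence $G_i=6k_1(b_i-b_{i+1})-3$, $i\le k_1$, is a subordinate family.

Apply Lemma \ref{tube} to it. Arrange the numbers $\min(|G'_i|,r)$ as $a_1\le a_2\le\dots$, and put $a_0=0$. By part (a) of that lemma, $a_{n+1}=r$. Put
\[\hat\rho_l=6(n+1)(a_{l+1}-a_l)/r-3,\qquad l=0,\dots,n .\]
On a component of $\{a_{l+1}>a_l\}$, the $l$ indices with the smallest values are fixed, and the other $G'_i$ do not vanish. At any point of it some $G'_i$ exceeds $2$. That function is then positive on the whole component. So $(\hat\rho_l)$ is subordinate, and it is $C$-Lipschitz.

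\textbf{4. The next state.} Apply Lemma \ref{tube} to the $2n+2$ functions $(\rho,\hat\rho)$. Denote the output by $(\bar\rho^j,\hat\rho')$, $r$, $Y^j$, $\iota^j$ and $\varpi^j$. Apply Lemma \ref{stretch}(b) to smooth approximations of $20\hat\rho'_i/r$. We obtain $1$-Lipschitz functions $\rho^{j+1}_i$ within $2$ of $20\hat\rho'_i/r$. Assign to each component of $\{\hat\rho_i>-3\}$ a set $O$ containing it. This divides $\{\rho_i^{j+1}>-10\}$ into pieces, which we give the weights $\omega_O$.

Steps 3 and 4 multiply weighted masses by a factor independent of $A$. Replacing $j$ by $j+1$ multiplies them by at most $e^n$. By \eqref{gain}, for large $A$ we have a state at level $j+1$. Fix $A$ accordingly.

Since $P\ge\frac\Lambda n|d\phi|^2$, Lemma \ref{tube}(c) shows that all $Y^j(U)$ and $Y^j(O)$ are $A_0$-tame, for a dimensional $A_0$. The set $N_2(\rho^{j+1},2)$ lies in the domain of $\varpi^j$. By Lemma \ref{tube}(b),
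\begin{equation}\label{carry}
\varpi^j\big(U'\cap N_2(\rho^{j+1},2)\big)\subset Y^j(O)\quad\text{for each new piece $U'$ assigned to }O .
\end{equation}

\textbf{5. The last level.} The barycentric subdivision of a fine triangulation gives $n+1$ smooth functions on $M$ with maximum at least $4$, such that the components of the sets where they exceed $-4$ have diameter at most $\delta$. Let $\lambda\ge1$ be a Lipschitz constant for them, and take $J\ge4(n+1)\lambda^4$. At level $J$ apply Lemma \ref{stretch}(b) to their pullbacks. The cost is at most $e^{J|d\phi|^2}$, which we pay by returning to $T=\frac\Lambda n\phi^*h$. We obtain a $1$-Lipschitz family $\hat\rho$, subordinate to finitely many sets $O$ with $\operatorname{diam}\phi(O)\le\delta$. Apply Lemma \ref{tube} to $(\rho,\hat\rho)$ once more to get $\bar\rho^J$ and $Y^J$.

\textbf{6. The zigzag.} Pull everything back to the last manifold $X$. Let $\cA_j$, $j\le J$, be close generic smoothings of $\bar\rho^j$, and let $\cA_{J+1}$ be one of the last $\hat\rho'$. The zero sets of $\cA_0$ are empty. On each cell some function is positive. So each cell $c$ of $\cA_j$ lies in a piece $U$ of level $j$, and by Lemma \ref{tube}(b) we may take $Y^j_c=Y^j(U)$. Likewise, for a cell of $\cA_{j+1}$ we take $Y^j(O)$, with $O$ as in \eqref{carry} or in Step 5. For a cell of $\cA_j\cup\cA_{j+1}$ we take the intersection of the two. For $j<J$ we then have morphisms
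\[(\cA_j,Y^j)\leftarrow(\cA_j\cup\cA_{j+1},Y^j)\to(\cA_{j+1},Y^j)\leftarrow(\cA_{j+1},\tilde Y)\to(\cA_{j+1},Y^{j+1}).\]
Here $\tilde Y=Y^{j+1}(N_2(\rho^{j+1},1))$, with subcomplexes $\tilde Y\cap Y^{j+1}_c$. It contains the image of the $2$-skeleton of $\cA_{j+1}$ by Lemma \ref{tube}(b). The third arrow is $\varpi^j\iota^{j+1}$, which is a morphism by \eqref{carry}. The other arrows are inclusions. The zigzag ends at $(\cA_J\cup\cA_{J+1},Y^J)$.
\end{proof}

\section{Families of cycles and the proof of Theorem \ref{general}}

\subsection{Small spaces of cycles.}
All chains have coefficients in $\Z_2$. For a complex $Y$, an element of $H_2(Y)$ is a set of surface atoms with zero total boundary. Call a subspace $V\subset H_2(Y)$ \emph{$r$-small} if its dimension and the total size of its support are at most $r$. Define
\[E_p(Y,r)=\bigoplus_{V_0\subset\dots\subset V_p}V_0,\]
the sum being over chains of $r$-small subspaces. The differential is the sum of the maps omitting one subspace, and there is an augmentation $E_0\to H_2(Y)$. The part formed by the subspaces of a fixed small $V$ is a resolution of $V$, since it is a cone.

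\begin{lemma}\label{acyclic}
Let $Y$ be $A$-tame. For every $r$ there is $r'=r'(A,r)$ such that $E_0(Y,r')\to H_2(Y)$ is onto, and every cycle of the augmented complex in $E_p(Y,r)$ bounds in $E(Y,r')$.
\end{lemma}

\begin{proof}
Let $B$ be the set of surface atoms with $\chi\le0$, and call the others caps. Their boundaries lie in $H_1(Y^1)$, where $Y^1$ is the $1$-skeleton. Let $W\subset H_1(Y^1)$ be spanned by the cycles made of arcs and by the circles met by atoms with $\chi<0$. Then $\dim W\le4A$. Modulo $W$, the boundary of an atom of $B$ is a sum of at most two circles, and that of a cap is at most one circle. So in $H_1(Y^1)/(W+\partial B)$ the distinct nonzero classes of caps are independent.

Consider a minimal set of caps which is dependent modulo $\partial B$. It splits into pairs and singletons whose boundaries lie in $W+\partial B$. By minimality there are at most $4A+1$ of these. So the set has at most $8A+2$ members.

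Choose a basis among the classes of caps modulo $\partial B$, greedily in order of increasing size. For each remaining cap $D$ we get a cycle $z_D$ consisting of $D$, at most $8A+1$ basis caps of no larger size, and atoms of $B$. These cycles, together with a basis of the cycles supported in $B$, form a basis of $H_2(Y)$. Its members have bounded size, which gives surjectivity.

The coefficient of $z_D$ in a cycle $z$ is nonzero only if $D$ belongs to $z$. Let $\pi_l$ be the projection killing the first $l$ basis vectors. It follows that if $V$ is $r$-small, then $\pi_lV+\pi_{l+1}V$ has dimension at most $2r$ and support of size at most $A+(8A+2)r$. The chain maps $(\pi_l)_*-(\pi_{l+1})_*$ and $(\pi_l-\pi_{l+1})_*$ agree on $H_2(Y)$. On the summand of a chain ending in $V_p$, both take values in the resolution of $\pi_lV_p+\pi_{l+1}V_p$. By acyclic carriers they are homotopic in $E(Y,r')$.

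Summing over $l$, the inclusion is homotopic to $\sum_l(\pi_l-\pi_{l+1})_*$. Each term takes values in the resolution of a single line, where cycles bound.
\end{proof}

\subsection{The fundamental class.}
Take $\delta$ small in terms of $M$, and apply Proposition \ref{scales}. We first make the cycles simplicial. Let $\Sigma\subset M$ be the union of the images of all the complexes. It is a compact rectifiable set of finite area. For a fine triangulation with uniformly shaped simplices, the Federer--Fleming construction \cite[\S3]{DS} gives a Lipschitz map $\varrho:M\to M$ which preserves each simplex, sends $\Sigma$ into the $2$-skeleton $M^2$, and multiplies the area of the part of $\Sigma$ in each simplex by at most $C$. If the mesh is small enough, the image of each of the finitely many subcomplexes of total size $s$ is sent to a set of area at most $C(s+1)/\Lambda$. We compose all maps to $M$ with $\varrho$. We regard $M^2$ as a complex, with size equal to $\Lambda$ times area.

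In a model, put $Y_f=\bigcap_{c\supset f}Y_c$ for each face $f$. Let $C_*(\cA)$ be the chain complex generated by the faces. By Lemma \ref{acyclic} and induction on dimension, there is a chain map
\[\Xi:C_k(\cA)\to E_{k-3}(Y,r),\qquad 3\le k\le n,\]
with $\Xi(f)\in E(Y_f,r)$, such that $\Xi(f)$ augments to $\varpi_*\partial f$ for each $3$-face $f$. Here $r=r(n)$, and any two such maps are homotopic after a bounded increase of $r$. A morphism does not increase the size of the support of a space of cycles, by the area formula. So, after composing with subdivision, it takes such a map for $(\cA',Y')$ to one for $(\cA,Y)$.

Push forward to $M^2$. For some $r=r(n)$, the class of $\Xi([X])$ in $H_{n-3}(E(M^2,r))$ is then the same for all models of the zigzag. For the first model we can take $\Xi=0$. Hence the cycle $o=\Xi([X])$ of the last model satisfies
\begin{equation}\label{bounds}
o=\partial b,\qquad b\in E_{n-2}(M^2,r).
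\end{equation}

We may pass to strictly increasing chains of nonzero subspaces. Let $Q_1$ be the $(n-2)$-skeleton of the simplicial complex of such chains. Let $Q_0$ consist of the simplices of dimension at most $n-3$ whose largest subspace has support of diameter at most $3\delta$. For the last model, $\Xi$ takes values over $Q_0$.

Embed $M$ isometrically in a Euclidean space, and let $\Pi$ be the nearest point projection. Send each vertex $V$ of $Q_0$ to a point of $\spt V$, and extend affinely to a map $a$. For $q$ in a simplex $s=(V_0\subset\dots\subset V_p)$ of $Q_0$ and $x\in\spt V_0$, put
\[\mathcal H(q,x,t)=\Pi\big((1-t)x+t\,a(q)\big),\qquad\Theta(s\otimes z)=\mathcal H_\#(s\times z\times[0,1]).\]
Then $\Theta$ raises degree by $3$, commutes with the boundary for $p\ge1$, and fills $z$ for $p=0$. The chain maps $\Theta\Xi$ and $\phi_\#$ give each $3$-face the same boundary, and both send a face $f$ into a ball of radius $C\delta$ around $\phi(f)$. Small balls are contractible, so the two maps are chain homotopic. Thus
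\begin{equation}\label{fund}
[\Theta(o)]=\phi_*[X]=[M].
\end{equation}

\begin{proof}[Proof of Theorem \ref{general}(b)]
Let $Z_1=\bigcup_s s\times\spt V_0\subset Q_1\times M^2$, and let $Z_0$ be its part over $Q_0$. Let $Z$ be $Z_1$ with the mapping cylinder of $Z_0\to Q_0$ attached. It projects to $Q=Q_1\cup(Q_0\times[0,1])$, which has dimension at most $n-2$. Map $Z$ to $M$ by the second projection on $Z_1$ and by $\mathcal H$ on the cylinder. Each fiber is a point or the support of an $r$-small subspace, and $\mathcal H(q,\cdot,t)$ is $2$-Lipschitz. So every fiber has area at most $4r/\Lambda$.

By \eqref{bounds}, $b+o\times[0,1]$ is an $n$-cycle in $Z$. The part $b$ maps into $M^2$. By \eqref{fund}, the image of the cycle represents $[M]$.
\end{proof}

\subsection{Min-max.}
By a \emph{family} we mean a map from a compact polyhedron to the mod $2$ $2$-cycles of $M$ which is continuous in the flat topology and has no concentration of mass. Sums of families are families. We use Almgren--Pitts theory in the form of a deformation theorem.

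\begin{theorem}[\cite{Al62,Al65,Pi}]\label{ap}
Suppose that $M$ contains no nonzero stationary integral $2$-varifold of mass at most $L$. Then every family on a sphere $S^k$, $k\ge0$, with supremum of masses less than $L$ extends to a family on the ball with the same bound.
\end{theorem}

This is the min-max theorem applied to a homotopy class within the sublevel set $\{\text{mass}<L\}$, as in \cite{NR}. The tightening and almost minimizing deformations \cite[4.3, 4.10]{Pi} and the interpolations (see also \cite{MN14}) raise the maximal mass by arbitrarily small amounts, so they stay in that class. A positive width is therefore the mass of a stationary integral varifold. If the width is zero, the family contracts by the isoperimetric construction of \cite{Al62}.

\begin{proof}[Proof of Theorem \ref{general}(a)]
Suppose that there is no such varifold of mass at most $4(r+1)^{n+1}/\Lambda$. For each simplex $s=(V_0\subset\dots\subset V_p)$ of $Q_1$ and each $z\in V_0$ we construct a family $h_s(z)$ on $s\times[0,1]$. It will be linear in $z$, compatible with faces, equal to $z$ on the bottom and equal to $0$ on the top.

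Over $Q_0$ use $\mathcal H(q,\cdot,t)_\#z$. Elsewhere proceed by induction on $p$. The family is already given on the boundary of the prism. Extend it by Theorem \ref{ap} for $z$ in a basis of $V_0$, and then linearly. Since $\dim V_0\le r$, the mass bound grows by a factor at most $r+1$ in each dimension. So the theorem applies throughout.

Now perform Almgren's gluing \cite{Al62}. Subdivide the prisms finely. By induction on dimension and the isoperimetric inequality, assign to each $l$-cell, $l\ge1$, an $(l+2)$-chain of small mass whose boundary is the sum of the chains assigned to its faces. Do this on a basis of $V_0$, for the smallest simplex $s$ whose prism contains the cell, and extend linearly. On the tops and bottoms use zero, and over $Q_0$ use the chains swept out by $\mathcal H$. Summing over each prism extends $\Theta$, as a chain map, to all simplices of $Q_1$. By \eqref{bounds}, $\Theta(o)=\partial\Theta(b)$. This contradicts \eqref{fund}.
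\end{proof}

\end{document}
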